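\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\RPA}{\mathrm{RPA}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
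\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jb}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Norm Approximation of Fermionic Mean-Field Dynamics by the Time-Dependent Random Phase Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Schr\"odinger dynamics of $N$ fermions in the coupled mean-field and semiclassical scaling limit, with a regular pair potential and a Slater determinant as initial state. Neither translation invariance nor stationarity is assumed. Under the usual semiclassical commutator bounds, we prove that the wave function is approximated in norm by the time-dependent random phase approximation around the Hartree solution, up to times of order $\log N$. We extend the approximation to an asymptotic expansion of arbitrary order and deduce a central limit theorem. By a bootstrap of single-mode estimates we also show that the one-particle density matrix stays at trace distance of order one from the Hartree solution, which is optimal, and that in three dimensions the Hartree approximation is valid without any commutator bounds.
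\end{abstract}

\section{Introduction and Main Result}
\label{sec:intro}

Our system consists of $N$ spinless fermions in $\XX=\RR^d$ or on the torus $\XX=\TT^d:=(\RR/2\pi\ZZ)^d$, where $d\ge2$. In the coupled mean-field and semiclassical scaling of \cite{NS81}, its Hamiltonian on $\cH:=\bigwedge^NL^2(\XX)$ is
\begin{equation}
H_N:=\sum_{j=1}^N-\hbar^2\Delta_{x_j}+\frac1N\sum_{i<j}V(x_i-x_j)\;,\qquad \hbar:=N^{-\frac1d}\;.
\end{equation}
With $\jb k:=1+|k|$, we impose on the potential the same condition as \cite{BPS14}:
\begin{equation}
\label{eq:V}
V(x)=\int\hat V(k)e^{ik\cdot x}\di k\;,\quad \hat V\text{ real and even}\;,\quad \norm V_*:=\int\jb k^2|\hat V(k)|\di k<\infty\;.
\end{equation}
On the torus, momenta range over $\ZZ^3$ if $d=3$ and over $\ZZ^d$ in general, and integrals over momenta are sums. The initial state is a normalized Slater determinant $\Omega$, and $\omega$ is the projection onto the span of its $N$ orbitals. Our aim is to describe the wave function
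\[
\psi_t:=e^{-itH_N/\hbar}\,\Omega
\]
for large $N$. Its one-particle reduced density matrix, with trace $N$, is denoted by $\gamma_t$. By time reversal it suffices to treat $t\ge0$.

\smallskip

The simplest approximation keeps the state a Slater determinant and evolves the orbitals self-consistently. For potentials of the form \eqref{eq:V} the exchange term is of lower order \cite[Appendix A]{BPS14}, so we use the Hartree equation
\begin{equation}
\label{eq:hartree}
i\hbar\partial_tu_t=(-\hbar^2\Delta+W_t)u_t\;,\qquad u_0=1\;,\qquad \omega_t:=u_t\omega u_t^*\;,
\end{equation}
with $W_t(x):=N^{-1}\int V(x-y)\omega_t(y,y)\di y$. As $V$ is bounded, it has a unique global mild solution. Its accuracy is usually tied to the size of certain commutators. Let $(w(k,y)g)(x):=e^{ik\cdot x}g(x+\hbar y)$, and write $\norm\cdot_\op$, $\norm\cdot_2$, and $\norm\cdot_1$ for the operator, Hilbert--Schmidt, and trace norms. We set
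\begin{equation}
\label{eq:sigma}
\eps:=(N\hbar)^{-\frac12}\;,\qquad \sigma^2:=1+\eps^2\sup_{|k|,|y|\le1}\norm{[w(k,y),\omega]}_1\;.
\end{equation}
For $d=3$ we have $\eps=N^{-1/3}$. Every Slater determinant satisfies $\sigma^2\le3/\hbar$. We call the initial data \emph{semiclassical} if $\sigma$ is bounded uniformly in $N$. This follows from the hypotheses $\norm{[e^{ik\cdot x},\omega]}_1\le CN\hbar\jb k$ and $\norm{[\hbar\nabla,\omega]}_1\le CN\hbar$ of \cite{BPS14}, which hold, for instance, for ground states of non-interacting fermions in a class of smooth traps \cite{FM20}.

After the derivations of the Vlasov equation in \cite{NS81,Spo81} and of the Hartree equation for short times in \cite{EESY04}, Benedikter, Porta, and Schlein \cite{BPS14} proved, for $d=3$ and under the hypotheses just recalled, that
\begin{equation}
\label{eq:BPS}
\norm{\gamma_t-\omega_t}_2\le C\exp(Ce^{Ct})\;,\qquad\norm{\gamma_t-\omega_t}_1\le CN^{\frac16}\exp(Ce^{Ct})\;.
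\end{equation}
Later work gave a different proof \cite{PP16} and treated other dimensions \cite{BD22}, mixed states \cite{BJPSS16}, magnetic fields \cite{BBMN25}, and, under further assumptions, singular potentials \cite{PRSS17,CLS24}.

These results concern reduced density matrices and do not determine $\psi_t$. Indeed, we will see that in general $\psi_t$ keeps a distance of order one from all Slater determinants. For bosons, the corresponding gap is filled by Bogoliubov theory, which yields a norm approximation \cite{Hep74,GMM10,LNS15}, a central limit theorem \cite{BKS13}, and an expansion to all orders \cite{BPPS21}. For fermions this role is expected to be played by the random phase approximation (RPA), in which particle--hole pairs are treated as bosons. The RPA is by now well established for the correlation energy \cite{BNPSS20,BNPSS21,CHN24}; see \cite{BLPS26} for an upper bound in the thermodynamic limit. For the dynamics, the only norm approximation in this scaling that we know of is due to Benedikter, Nam, Porta, Schlein, and Seiringer \cite{BNPSS22}. It describes collective excitations of the Fermi ball on $\TT^3$, for $\hat V\ge0$ of compact support. There the Hartree solution is constant and explicit, and the bosons are built from patches of the Fermi surface.

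Here we prove the norm approximation around a general Hartree solution. Throughout, $C$ stands for a constant that depends only on $d$ and $\norm V_*$ and need not be the same at each occurrence. Further dependencies are shown by subscripts.

\begin{theorem}[Main Result]
\label{thm:main}
Assume \eqref{eq:V} and let $\Omega$ be any Slater determinant. Then the following holds for all $t\ge0$.
\begin{itemize}
\item The state $\psi_t^{\RPA}$ of \eqref{eq:psiRPA}, which is determined by the Hartree solution and the linearized Hartree flow, satisfies
\begin{equation}
\label{eq:main}
\norm{\psi_t-\psi_t^{\RPA}}\le C\sigma^Ce^{Ct}\,\eps\;.
\end{equation}
\item For every $m\in\mathbb N$, the state $\psi_t^{(m)}$ of \eqref{eq:psim}, which is obtained by applying to $\psi_t^{\RPA}$ an explicit polynomial of degree at most $6m$ in pair creation operators, satisfies
\begin{equation}
\label{eq:mainm}
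\norm{\psi_t-\psi_t^{(m)}}\le C_m\sigma^{C_m}e^{C_mt}\,\eps^{m+1}\;.
\end{equation}
\end{itemize}
\end{theorem}

For semiclassical data in three dimensions the error in \eqref{eq:main} is $Ce^{Ct}N^{-1/3}$, which is small up to a fixed fraction of the time $\log N$. No sign or smallness condition on $V$ is needed. The proof is completed in Section~\ref{sec:proofmain}. It also covers initial states that are already correlated and excited; see Theorem~\ref{thm:general}.

Our treatment of occupation numbers takes its lead from Benedikter and Lill \cite{BL23}, who computed the momentum distribution of an RPA trial state (see also \cite{BLN25}). Their idea is to estimate the deviation from bosonic commutation relations by information on single fermionic modes, and to improve the resulting bounds by inserting them repeatedly into Duhamel's formula. This idea resembles the iteration on the pair amplitudes of an approximate solution that gives Theorem~\ref{thm:main}. Applied to the occupation numbers of the exact solution, starting as in \cite{BL23} from the Pauli principle, it gives the next theorem.

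\begin{theorem}[Occupation Numbers]
\label{thm:occ}
Under the assumptions of Theorem~\ref{thm:main},
\begin{equation}
\label{eq:occ}
\norm{\gamma_t-\omega_t}_\op\le Ce^{Ct}\sigma^2\eps^2\;,\qquad\norm{\gamma_t-\omega_t}_1\le Ce^{Ct}\sigma^4\;.
\end{equation}
\end{theorem}

This is proven in Section~\ref{sec:proofocc}. Let $d=3$. For semiclassical data, \eqref{eq:occ} removes from \eqref{eq:BPS} both the factor $N^{1/6}$ and one of the two exponentials. Errors of order one were previously available for special observables \cite{EESY04,BPS14}. Moreover, the ordered eigenvalues of $\gamma_t$ jump by at least $1-Ce^{Ct}N^{-2/3}$ after the $N$-th one. For an \emph{arbitrary} Slater determinant, $\sigma^2\le3/\hbar$ gives
\begin{equation}
N^{-1}\norm{\gamma_t-\omega_t}_1\le Ce^{Ct}N^{-\frac13}\;.
\end{equation}
Thus the commutator hypotheses of \cite{BPS14} are not needed for convergence in trace norm.

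The norm approximation also determines the fluctuations around the Hartree solution. Their natural scale is $\sqrt{N\hbar}=\eps^{-1}$.

\begin{theorem}[Central Limit Theorem]
\label{thm:clt}
Under the assumptions of Theorem~\ref{thm:main}, let $O$ be a self-adjoint operator on $L^2(\XX)$ with $\norm O_\op\le1$, and set $R:=1+\eps\norm{[O,\omega_t]}_2$. With the variance $v_t(O)$ of \eqref{eq:variance}, we have for all $\lambda\in\RR$
\begin{equation}
\Big|\big\langle\psi_t,e^{i\lambda\eps(\sum_{j}O_j-\tr O\omega_t)}\psi_t\big\rangle-e^{-\frac12\lambda^2v_t(O)}\Big|\le C\sigma^Ce^{Ct}R^2(1+|\lambda|)^3\,\eps\;.
\end{equation}
\end{theorem}

The proof is in Section~\ref{sec:proofclt}. If $O$ is multiplication by a function $f$ with $\int\jb k|\hat f(k)|\di k\le1$, then $R\le C\sigma e^{Ct}$ by Lemma~\ref{lem:comm}.

Our arguments rely on \eqref{eq:V} and do not cover the Coulomb potential. We do not claim that the expansion \eqref{eq:mainm} converges as $m\to\infty$, nor that exponential growth in time is sharp near stable equilibria such as the one in \cite{BNPSS22}.

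\subsection{Comparison with the Physics Literature}

The algebraic devices we use are classical. The identification of the RPA with the linearized self-consistent field equation goes back to \cite{EC59}. In the language of quantum chemistry, $\psi_t^{\RPA}$ is a coupled cluster doubles state. Equation \eqref{eq:riccati} below is the time-dependent form of the ring approximation for its amplitudes, whose stationary form is known to be equivalent to the RPA \cite{Fre77,BiL78,SHS08}. Lemma~\ref{lem:dyson} is the Dyson boson mapping, reviewed in \cite{KM91}. The representation of an RPA state as a Gaussian superposition of Slater determinants, used in Lemma~\ref{lem:number}, comes from the generator coordinate method \cite{JS64}. What we add are the estimates which show that these constructions approximate the $N$-body dynamics.

\section{Construction of the Approximating State}
\label{sec:state}

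We write $P:=\omega$ and $Q:=1-\omega$, and $\dG(A):=\sum_{j=1}^NA_j$ for a one-particle operator $A$. Inner products are antilinear in the first argument, and integrals of operators are understood strongly.

\paragraph{Particle--hole pairs} Let $\fK$ be the Hilbert space of Hilbert--Schmidt operators $X$ with $X=QXP$. For $X\in\fK$ we define
\begin{equation}
b^*(X):=\dG(X)\;,\qquad b(X):=\dG(X^*)\;,\qquad\cN:=\dG(Q)\;.
\end{equation}
The operator $\cN$ counts particle--hole pairs. It satisfies $0\le\cN\le N$, and its kernel is spanned by $\Omega$. The operators $b^*(X)$ raise $\cN$ by one. They commute with each other because $XX'=0$ for $X,X'\in\fK$.

\paragraph{Collective modes} With $f_k(x):=\cos(k\cdot x)+\sin(k\cdot x)$, evenness of $\hat V$ gives
\begin{equation}
\label{eq:hartley}
V(x-y)=\int\hat V(k)f_k(x)f_k(y)\di k\;.
\end{equation}
The pairs created by the interaction at time $t$ have the wave functions
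\begin{equation}
X_k(t):=\eps\,QF_k(t)P\in\fK\;,\qquad\text{where}\quad F_k(t):=u_t^*f_ku_t\;.
\end{equation}
They are continuous in $(k,t)$ since $P$ has finite rank. We omit the time argument when it is clear. If \eqref{eq:hartree} is linearized with the ansatz $\delta\omega_t=u_t(G_t+G_t^*)u_t^*$, $G_t\in\fK$, one finds
\begin{equation}
\label{eq:linearized}
i\partial_tG_t=\int\hat V(k)\,2\Re\langle X_k(t),G_t\rangle\,X_k(t)\di k\;.
\end{equation}
The generator is bounded, real-linear, and norm continuous in $t$. We denote the flow by $\Theta_t:G_0\mapsto G_t$ and its transpose with respect to $\Re\langle\cdot,\cdot\rangle$ by $\Theta_t^{\mathsf T}$. The variance in Theorem~\ref{thm:clt} is
\begin{equation}
\label{eq:variance}
v_t(O):=\norm{\Theta_t^{\mathsf T}(\eps\,Qu_t^*Ou_tP)}_2^2\;.
\end{equation}

\paragraph{The correlation kernel} By a \emph{kernel} we mean an antilinear trace class map $Z:\fK\to\fK$ that is symmetric, $\langle G,ZG'\rangle=\langle G',ZG\rangle$. By the Takagi decomposition there are orthonormal $E_j\in\fK$ and summable $s_j\ge0$ such that
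\begin{equation}
\label{eq:takagi}
ZG=\sum_js_j\langle G,E_j\rangle E_j\;,\qquad\text{and we put}\quad B(Z):=\frac12\sum_js_j\,b^*(E_j)^2\;.
\end{equation}
We let the kernel evolve according to the Riccati equation
\begin{equation}
\label{eq:riccati}
i\partial_tZ_tG=\int\hat V(k)\langle G,Y_k(t)\rangle\,Y_k(t)\di k\;,\qquad Y_k(t):=X_k(t)+Z_tX_k(t)\;.
\end{equation}
We will see that for $Z_0=0$ its solution is $Z_t=S_tU_t^{-1}$, where $U_t$ and $S_t$ are the linear and antilinear parts of $\Theta_t$.

\paragraph{The RPA state} For $Z_0=0$, and with $\mu_t:=\frac12(V(0)+\tr W_t\omega_t)$, we define
\begin{equation}
\label{eq:psiRPA}
\begin{aligned}
\psi_t^{\RPA}&:=e^{i\theta_t}\,u_t^{\otimes N}\,\frac{e^{B(Z_t)}\Omega}{\norm{e^{B(Z_t)}\Omega}}\;,\\
\theta_t&:=\int_0^t\Big(\frac{\mu_s}\hbar-\frac12\int\hat V(k)\Re\langle X_k(s),Y_k(s)\rangle\di k\Big)\di s\;.
\end{aligned}
\end{equation}
The exponential is a finite sum, and the denominator is at least one.

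\subsection{Optimality of the Results}

The correlations in \eqref{eq:psiRPA} cannot be omitted, and for semiclassical data the powers of $N$ in \eqref{eq:occ} cannot be improved. This is seen already in the simplest example, which we treat in Section~\ref{sec:proofclt}.

\begin{proposition}[Optimality]
\label{prop:opt}
Let $\XX=\TT^d$, assume \eqref{eq:V}, and suppose $\hat V(\ell)\ne0$ for some $\ell\ne0$. Let $\Omega$ be the Slater determinant of the plane waves with momenta in $B_{\mathrm F}:=\{q\in\ZZ^d:|q|\le k_{\mathrm F}\}$. Then $\sigma\le C$. Moreover there are $c,t_0>0$, depending on $d$ and $V$, such that for each $t\in(0,t_0]$ and all sufficiently large $k_{\mathrm F}$
\[
\inf_\phi\norm{\psi_t-\phi}\ge ct\;,\qquad\norm{\gamma_t-\omega_t}_\op\ge ct^2\eps^2\;,\qquad\norm{\gamma_t-\omega_t}_1\ge ct^2\;,
\]
where the infimum is over all normalized Slater determinants $\phi$.
\end{proposition}

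\section{Strategy of Proof of the Main Theorem}
\label{sec:strategy}

Since the many-body evolution is unitary, it is enough to construct states that solve the Schr\"odinger equation up to a small defect. We construct them in an exactly bosonic algebra and map them back to $\cH$.

\paragraph{The Interaction Picture} By \eqref{eq:hartley} and completion of the square,
\[
H_N=\dG(-\hbar^2\Delta+W_t)-\mu_t+\frac1{2N}\int\hat V(k)\big(\dG(f_k)-\tr f_k\omega_t\big)^2\di k\;.
\]
For bounded $A$ let $\Xi(A):=\dG(A)-\tr PA$, and set
\begin{equation}
\Phi_k(t):=\eps\,\Xi(F_k(t))\;,\qquad L_t:=\frac12\int\hat V(k)\Phi_k(t)^2\di k\;.
\end{equation}
The operators $L_t$ are bounded, self-adjoint, and strongly continuous in $t$. If $\cU(t,s)$ is the unitary propagator of $i\partial_t\xi=L_t\xi$, then
\begin{equation}
\label{eq:picture}
e^{-itH_N/\hbar}=e^{\frac i\hbar\int_0^t\mu_s\di s}\,u_t^{\otimes N}\,\cU(t,0)\;.
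\end{equation}
So we have to approximate $\xi_t:=\cU(t,0)\Omega$.

\paragraph{Bosonization} Let $c^*(G)$ be commuting symbols depending linearly on $G\in\fK$. Let $\cP_0:=\mathbb C$, and let $\cP_n$ be the completion of the homogeneous polynomials of degree $n$ in the projective norm
\[
\norm p_\pi:=\inf\Big\{\sum_j\prod_{i=1}^n\norm{G_{j,i}}_2\;:\;p=\sum_jc^*(G_{j,1})\cdots c^*(G_{j,n})\Big\}\;.
\]
On $\cP_{\le n}:=\cP_0\oplus\dots\oplus\cP_n$ we use the sum of these norms, which is submultiplicative. For a monomial $p=c^*(G_1)\cdots c^*(G_n)$, let $p^{[i]}$ and $p^{[ij]}$ be the monomials with the indicated factors removed. For $X\in\fK$ and bounded $A$ we define
\begin{equation}
\label{eq:ops}
\begin{aligned}
Jp&:=b^*(G_1)\cdots b^*(G_n)\Omega\;,&\partial_Xp&:=\sum_i\langle X,G_i\rangle\,p^{[i]}\;,\\
\delta_Ap&:=\sum_ic^*(QAG_i-G_iAP)\,p^{[i]}\;,\quad&\beta_Xp&:=\sum_{i\ne j}c^*(G_iX^*G_j)\,p^{[ij]}\;.
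\end{aligned}
\end{equation}
These maps extend continuously to $\cP_n$, and their norms there obey
\begin{equation}
\label{eq:opnorms}
\norm{\partial_X}\le n\norm X_2\;,\qquad\norm{\delta_A}\le2n\norm A_\op\;,\qquad\norm{\beta_X}\le n^2\norm X_\op\;.
\end{equation}
Since $J$ vanishes in degrees above $N$, all four maps are defined on formal power series. Elements $z\in\cP_2$ correspond bijectively to kernels through $\partial_Gz=c^*(ZG)$. In the notation of \eqref{eq:takagi},
\[
z=\frac12\sum_js_j\,c^*(E_j)^2\;,\qquad\norm z_\pi=\frac12\sum_js_j\;,\qquad Je^z=e^{B(Z)}\Omega\;.
\]
In Lemma~\ref{lem:dyson} we verify the exact relation
\begin{equation}
\label{eq:intertwine}
\Phi_kJ=J\big(c^*(X_k)+\partial_{X_k}+\fe_k\big)\;,\qquad\fe_k:=\eps\delta_{F_k}-\beta_{X_k}\;.
\end{equation}
The first two terms form a bosonic field of size $\norm{X_k}_2$, which is of order one. The Pauli principle enters through $\beta_{X_k}$. By \eqref{eq:opnorms}, this term sees only $\norm{X_k}_\op\le\sqrt2\eps$, the largest amplitude with which $b^*(X_k)$ populates a single fermionic mode.

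\paragraph{The Bootstrap} Fix $T\ge0$, a polynomial $p_\ini\in\cP_{\le n}$, and $z_\ini\in\cP_2$ whose kernel satisfies $\norm{Z_\ini}_\op<1$. All estimates will be polynomial in
\begin{equation}
\label{eq:Lambda}
\Lambda:=2\sigma e^T+\norm{p_\ini}_\pi+\norm{z_\ini}_\pi+(1-\norm{Z_\ini}_\op)^{-1}\;.
\end{equation}
As $\Lambda\ge2$, constant prefactors can be absorbed into powers of $\Lambda$. Let $z_t$ correspond to the solution of \eqref{eq:riccati} with $Z_0=Z_\ini$, and define a scalar $\nu_t$ by $\nu_0:=\norm{Je^{z_\ini}}^{-1}$ and the second of the equations
\begin{equation}
\label{eq:znu}
i\partial_tz_t=\frac12\int\hat V(k)\,c^*(Y_k)^2\di k\;,\qquad i\partial_t\nu_t=\frac{\nu_t}2\int\hat V(k)\langle X_k,Y_k\rangle\di k\;.
\end{equation}
The first equation is a restatement of \eqref{eq:riccati}. Conjugation with $e^{z_t}$ turns the two parts of \eqref{eq:intertwine} into
\[
\varphi_k:=e^{-z_t}\big(c^*(X_k)+\partial_{X_k}\big)e^{z_t}=c^*(Y_k)+\partial_{X_k}\;,\qquad\tilde\fe_k:=e^{-z_t}\fe_ke^{z_t}\;.
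\]
We introduce the bosonized generator and the bosonization error,
\begin{equation}
\label{eq:ME}
\begin{aligned}
\cM_t&:=\int\hat V(k)\Big(c^*(Y_k)\partial_{X_k}+\frac12\partial_{X_k}^2\Big)\di k\;,\\
\cE_t&:=\frac12\int\hat V(k)\big(\varphi_k\tilde\fe_k+\tilde\fe_k\varphi_k+\tilde\fe_k^2\big)\di k\;.
\end{aligned}
\end{equation}
We have $\varphi_k^2=c^*(Y_k)^2+\langle X_k,Y_k\rangle+2c^*(Y_k)\partial_{X_k}+\partial_{X_k}^2$, and the first two summands are cancelled by \eqref{eq:znu}. Hence every differentiable family of polynomials $p=p(t)$ satisfies
\begin{equation}
\label{eq:defect}
(i\partial_t-L_t)\,\nu_tJ(pe^{z_t})=\nu_tJ(re^{z_t})\;,\qquad r:=(i\partial_t-\cM_t-\cE_t)p\;.
\end{equation}
We call $r$ the \emph{defect} of $p$. It is removed step by step through the linear equations
\begin{equation}
\label{eq:recursion}
\begin{aligned}
(i\partial_t-\cM_t)p_0&=0\;,&p_0(0)&=p_\ini\;,\\
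(i\partial_t-\cM_t)p_j&=\cE_tp_{j-1}\;,\qquad&p_j(0)&=0\qquad(j\ge1)\;.
\end{aligned}
\end{equation}
Each step gains a factor $\eps$. The bosonic input is the following statement, proven in Section~\ref{sec:bosonized}.

\begin{proposition}[Bosonized Dynamics]
\label{prop:bos}
Equation \eqref{eq:riccati} has a unique global solution with $Z_0=Z_\ini$. For $0\le s\le t\le T$,
\[
\norm{z_t}_\pi\le\Lambda^C\;,\qquad\norm{Z_t}_\op\le1-\Lambda^{-C}\;,
\]
and for every $n'$ the propagator of $i\partial_tp=\cM_tp$ from $s$ to $t$ maps $\cP_{\le n'}$ to itself with norm at most $\Lambda^{C_{n'}}$.
\end{proposition}

The outcome of the bootstrap is a version of the main theorem for correlated initial data.

\begin{theorem}[Expansion of the Fluctuation Dynamics]
\label{thm:general}
Assume \eqref{eq:V} and let
\[
\xi_t^{(m)}:=\nu_tJ\big((p_0(t)+\dots+p_m(t))e^{z_t}\big)\;.
\]
There is a constant $C_*$, depending only on $d$ and $\norm V_*$, such that if $\eps\Lambda^{C_*}\le1$, then for all $m\ge0$ and $0\le t\le T$
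\begin{equation}
\norm{\cU(t,0)\,\nu_0J(p_\ini e^{z_\ini})-\xi_t^{(m)}}\le\Lambda^{C_{m,n}}\eps^{m+1}\;.
\end{equation}
\end{theorem}

The states of Theorem~\ref{thm:main} correspond to $z_\ini=0$ and $p_\ini=1$, for which $p_0\equiv1$. They are
\begin{equation}
\label{eq:psim}
\psi_t^{(m)}:=e^{\frac i\hbar\int_0^t\mu_s\di s}\,u_t^{\otimes N}\,\xi_t^{(m)}/\norm{\xi_t^{(m)}}\;.
\end{equation}
In particular $\psi_t^{(0)}=\psi_t^{\RPA}$. Should $\xi_t^{(m)}$ vanish, we set $\psi_t^{(m)}:=\psi_t^{\RPA}$.

\section{Pair Operators and Their Bosonic Representation}
\label{sec:pairs}

For bounded $A$ let $D(A):=\Xi(QAQ+PAP)$. This operator commutes with $\cN$, and
\begin{equation}
\label{eq:split}
\Xi(A)=b^*(QAP)+b(QA^*P)+D(A)\;.
\end{equation}
The following bounds are standard; compare \cite[Lemma~3.1]{BPS14}.

\begin{lemma}[Bounds on One-Body Operators]
\label{lem:basic}
For $X\in\fK$, bounded $A$, and $\phi\in\cH$,
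\begin{gather}
\norm{\dG(A)}_\op\le\min\{\norm A_1,N\norm A_\op\}\;,\qquad\norm{D(A)\phi}\le2\norm A_\op\norm{\cN\phi}\;,\label{eq:pauli}\\
\norm{b(X)\phi}\le\norm X_2\norm{\cN^{\frac12}\phi}\;,\qquad\norm{b^*(X)\phi}\le\norm X_2\norm{(\cN+1)^{\frac12}\phi}\;,\label{eq:bbound}\\
\norm{\Xi(A)\phi}\le4\min\big\{\sqrt N\norm A_\op\norm{(\cN+1)^{\frac12}\phi},\ \norm A_2\norm{(\cN+1)\phi}\big\}\;.\label{eq:Xibound}
\end{gather}
\end{lemma}
\begin{proof}
Let $a^*(g)$ and $a(g)$ be the fermionic creation and annihilation operators. The bound by $\norm A_1$ follows from the singular value decomposition and the Pauli bound $\norm{a(g)}_\op\le\norm g$. The bound by $N\norm A_\op$ is the triangle inequality. On the eigenspace $\cN=n$, the operator $\dG(QAQ)$ is a one-body operator for $n$ particles. With an orthonormal basis $(h_i)$ of the range of $P$, the operator $\Xi(PAP)=-\sum_{i,j}\langle h_i,Ah_j\rangle a(h_j)a^*(h_i)$ is a one-body operator for $n$ holes. Each has norm at most $n\norm A_\op$.

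If $X=\sum_jx_j|g_j\rangle\langle h_j|$ is a singular value decomposition, the $g_j$ are orthonormal in the range of $Q$, so
\begin{equation}
\label{eq:svd}
\norm{b(X)\phi}\le\sum_jx_j\norm{a(g_j)\phi}\le\norm X_2\norm{\cN^{\frac12}\phi}\;.
\end{equation}
Taking adjoints between eigenspaces of $\cN$ gives the bound for $b^*(X)$. Finally, \eqref{eq:Xibound} follows from \eqref{eq:split}, $\norm{QAP}_2\le\sqrt N\norm A_\op$, and $\cN\le N$.
\end{proof}

\begin{lemma}[Bosonic Representation]
\label{lem:dyson}
For $X\in\fK$ and bounded $A$,
\[
b^*(X)J=Jc^*(X)\;,\qquad D(A)J=J\delta_A\;,\qquad b(X)J=J(\partial_X-\beta_X)\;.
\]
In particular, \eqref{eq:intertwine} holds.
\end{lemma}
\begin{proof}
The first identity is the definition of $J$. From $[\dG(A),\dG(A')]=\dG([A,A'])$ we obtain, for $G,G'\in\fK$,
\begin{align*}
[D(A),b^*(G)]&=b^*(QAG-GAP)\;,\\
[b(X),b^*(G)]&=\langle X,G\rangle+D([X^*,G])\;,\\
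[D([X^*,G]),b^*(G')]&=-b^*(GX^*G'+G'X^*G)\;.
\end{align*}
Now commute $D(A)$ and $b(X)$ through $b^*(G_1)\cdots b^*(G_n)$, and use that all operators $D(\cdot)$ and $b(\cdot)$ annihilate $\Omega$. By \eqref{eq:split} we have $\Phi_k=b^*(X_k)+b(X_k)+\eps D(F_k)$, which gives \eqref{eq:intertwine}.
\end{proof}

\section{Controlling the Hartree Flow}
\label{sec:hartree}

We will use Gr\"onwall's lemma in the following form. If $g\ge0$ is locally bounded and $g(t)\le ae^{b(t-s)}+c\int_s^te^{b(t-\tau)}g(\tau)\di\tau$ for $t\ge s$, then $g(t)\le ae^{(b+c)(t-s)}$. The first estimate of the next lemma is a variant of \cite[Proposition~3.4]{BPS14}.

\begin{lemma}[Commutator Bounds]
\label{lem:comm}
There is $C_0\ge1$, depending only on $d$ and $\norm V_*$, such that for $0\le s\le t$
\begin{align}
\norm{[F_k(t),P]}_1&\le C\sigma^2\eps^{-2}\jb ke^{C_0t}\;,\label{eq:comm1}\\
\norm{[F_k(t),F_l(s)]}_\op&\le C\hbar\jb k\jb le^{C_0(t-s)}\;.\label{eq:comm2}
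\end{align}
Consequently,
\begin{equation}
\label{eq:Xbounds}
\norm{X_k(t)}_\op\le\sqrt2\eps\;,\quad\norm{X_k(t)}_2\le C\sigma\jb ke^{C_0t}\;,\quad\norm{X_k(t)}_1\le C\sigma^2\eps^{-1}\jb ke^{C_0t}\;.
\end{equation}
\end{lemma}
\begin{proof}
Let $\norm\cdot_\sharp$ be the trace norm or the operator norm, let $\norm K_\sharp<\infty$, and put
\[
g(t):=\sup_{|k|,|y|\le1}\norm{[u_t^*w(k,y)u_t,K]}_\sharp\le2\norm K_\sharp\;.
\]
Up to a phase, an arbitrary $w(k,y)$ is a product of at most $C(1+|k|+|y|)$ of the unitaries in this supremum. By the Leibniz rule,
\begin{equation}
\label{eq:leibniz}
\norm{[u_t^*w(k,y)u_t,K]}_\sharp\le C(1+|k|+|y|)\,g(t)\;.
\end{equation}
Now let $|k|,|y|\le1$. With $y_\tau:=y+2(t-\tau)k$, the free evolution gives
\[
w_\tau:=e^{-i(t-\tau)\hbar\Delta}w(k,y)e^{i(t-\tau)\hbar\Delta}=e^{i(t-\tau)\hbar|k|^2}w(k,y_\tau)\;,
\]
and Duhamel's formula reads
\[
u_t^*w(k,y)u_t=u_s^*w_su_s+\frac i\hbar\int_s^tu_\tau^*[W_\tau,w_\tau]u_\tau\di\tau\;.
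\]
Here $W_\tau(x)=\int\hat W_\tau(l)e^{il\cdot x}\di l$ with $|\hat W_\tau|\le|\hat V|$, and
\begin{equation}
\label{eq:weyl}
[e^{il\cdot x},w(k,y_\tau)]=(1-e^{i\hbar l\cdot y_\tau})\,w(k+l,y_\tau)\;.
\end{equation}
The prefactor is at most $\hbar|l||y_\tau|$ in modulus. Taking the commutator with $K$ and using \eqref{eq:leibniz} and \eqref{eq:V}, we get
\[
g(t)\le C(1+t-s)g(s)+C\int_s^t(1+t-\tau)^2g(\tau)\di\tau\;.
\]
Hence $g(t)\le Ce^{C_0(t-s)}g(s)$. For $K=P$ and the trace norm, $g(0)\le\sigma^2\eps^{-2}$. For $K=F_l(s)$ and the operator norm, $g(s)\le\sqrt2\hbar|l|$ by \eqref{eq:weyl}. Since
\begin{equation}
\label{eq:fk}
f_k=\tfrac{1-i}2\,w(k,0)+\tfrac{1+i}2\,w(-k,0)\;,
\end{equation}
\eqref{eq:leibniz} yields \eqref{eq:comm1} and \eqref{eq:comm2}. For \eqref{eq:Xbounds} we use $\norm{F_k}_\op\le\sqrt2$, $X_k=\eps Q[F_k,P]$, and $\norm X_2^2\le\norm X_\op\norm X_1$.
\end{proof}

\begin{lemma}[Linear Response]
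\label{lem:volterra}
Let
\[
\kappa_{kl}(t,s):=i\eps^2\tr P[F_l(s),F_k(t)]=2\Im\langle X_k(t),X_l(s)\rangle\;.
\]
Suppose that $g_k(t)$ is continuous, that $\sup_k\jb k^{-1}|g_k(t)|$ is locally bounded, and that
\[
g_k(t)=h_k(t)+\int_0^t\!\!\int\hat V(l)\kappa_{kl}(t,s)g_l(s)\di l\di s\;.
\]
Then $|g_k(t)|\le C\jb ke^{Ct}\sup_{s\le t}\sup_l\jb l^{-1}|h_l(s)|$.
\end{lemma}
\begin{proof}
Since $\tr P=N$ and $\eps^2N\hbar=1$, \eqref{eq:comm2} gives $|\kappa_{kl}(t,s)|\le C\jb k\jb le^{C_0(t-s)}$. Apply Gr\"onwall's lemma to $\sup_k\jb k^{-1}|g_k(t)|$.
\end{proof}

The bound on $\kappa$ does not involve $\sigma$ and depends on time only through $t-s$. This is why all our estimates are polynomial in $\sigma$ and grow like a single exponential.

\section{Controlling the Bosonized Dynamics}
\label{sec:bosonized}

\begin{proof}[Proof of Proposition~\ref{prop:bos}]
Uniqueness holds because \eqref{eq:riccati} is a locally Lipschitz differential equation. For existence we use the usual reduction of a Riccati equation to a linear one.

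\smallskip
\noindent\underline{The linearized flow:} Let $G_t$ solve \eqref{eq:linearized}. Integrating that equation shows that $g_k(t):=2\Re\langle X_k(t),G_t\rangle$ satisfies the equation of Lemma~\ref{lem:volterra} with $h_k(t)=2\Re\langle X_k(t),G_0\rangle$. Thus $|g_k(t)|\le C\sigma\jb ke^{Ct}\norm{G_0}_2$. Inserting this into \eqref{eq:linearized} gives $\norm{\Theta_t}_\op\le C\sigma^2e^{Ct}\le\Lambda^C$. For a second solution $G_t'$, with coefficients $g_k'$, we have
\[
\partial_t\Im\langle G_t,G_t'\rangle=\frac12\int\hat V(k)(g_kg_k'-g_k'g_k)\di k=0\;.
\]

\noindent\underline{The kernel:} Write $\Theta_t(1+Z_\ini)=U_t+S_t$ with $U_t$ linear and $S_t$ antilinear. Then $U_0=1$, $S_0=Z_\ini$, and $\norm{U_t}_\op\le\Lambda^C$. The quantity $\Im\langle(U_t+S_t)G,(U_t+S_t)G'\rangle$ is independent of $t$. Multiply $G$ and $G'$ by a common phase $e^{i\vartheta}$ and compare Fourier coefficients in $\vartheta$. This shows that
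\[
\Im\big(\langle U_tG,U_tG'\rangle+\langle S_tG,S_tG'\rangle\big)\qquad\text{and}\qquad\langle U_tG,S_tG'\rangle-\langle U_tG',S_tG\rangle
\]
are separately conserved. The second expression vanishes, as it does so at $t=0$. The first, with $G'=iG$, gives
\begin{equation}
\label{eq:US}
\norm{U_tG}_2^2-\norm{S_tG}_2^2=\norm G_2^2-\norm{Z_\ini G}_2^2\ge\Lambda^{-1}\norm G_2^2\;.
\end{equation}
So $U_t$ is uniformly bounded below. It is norm continuous with $U_0=1$, hence invertible by the method of continuity, and $\norm{U_t^{-1}}_\op\le\Lambda^{1/2}$. The antilinear map $Z_t:=S_tU_t^{-1}$ is symmetric, and \eqref{eq:US} implies
\[
\norm{Z_t}_\op^2\le1-\Lambda^{-1}\norm{U_t}_\op^{-2}\le1-\Lambda^{-C}\;.
\]
With $Y_k=X_k+Z_tX_k$ and the symmetry of $Z_t$, the linear and antilinear parts of \eqref{eq:linearized} become
\begin{equation}
\label{eq:UdotSdot}
i\partial_tU_tG=\int\hat V(k)\langle Y_k,U_tG\rangle X_k\di k\;,\qquad i\partial_tS_tG=\int\hat V(k)\langle U_tG,Y_k\rangle X_k\di k\;.
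\end{equation}
Since $Z_t$ is antilinear,
\[
(\partial_tZ_t)U_tG=\partial_tS_tG-Z_t\partial_tU_tG=-i\int\hat V(k)\langle U_tG,Y_k\rangle(X_k+Z_tX_k)\di k\;,
\]
which is \eqref{eq:riccati}. It follows that $Z_t$ is the kernel of
\[
z_t=z_\ini-\frac i2\int_0^t\!\!\int\hat V(k)\,c^*(Y_k(s))^2\di k\di s\;.
\]
As $\norm{Y_k}_2\le2\norm{X_k}_2\le\Lambda^C\jb k$, this is a $C^1$ curve in $\cP_2$ with $\norm{z_t}_\pi\le\Lambda^C$.

\smallskip
\noindent\underline{The propagator:} By \eqref{eq:UdotSdot}, $i\partial_tU_t=\cA_tU_t$ with $\cA_t:=\int\hat V(k)|X_k\rangle\langle Y_k|\di k$. Therefore $i\partial_t(U_t^*)^{-1}=\cA_t^*(U_t^*)^{-1}$. The first summand of $\cM_t$ in \eqref{eq:ME} is the derivation sending $c^*(G)$ to $c^*(\cA_t^*G)$. Its propagator replaces each factor $c^*(G)$ of a monomial by $c^*((U_t^*)^{-1}U_s^*G)$, so it has norm at most $\Lambda^{Cn'}$ on $\cP_{\le n'}$. The second summand of $\cM_t$ has norm at most $(n')^2\Lambda^C$ and lowers the degree by two. The Dyson series with respect to this summand thus ends after at most $n'/2$ iterations, and the claimed bound follows.
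\end{proof}

For the central limit theorem we record that, if $Z_\ini=0$,
\begin{equation}
\label{eq:extra}
\Theta_t=(1+Z_t)U_t\;,\qquad1-Z_t^2=(U_tU_t^*)^{-1}\;,\qquad\norm{Z_tG}_\op\le\eps\Lambda^C\norm G_2\;.
\end{equation}
The second identity is \eqref{eq:US}. The last bound concerns the norm of $Z_tG$ as an operator on $L^2(\XX)$. It follows by integrating the second equation of \eqref{eq:UdotSdot} with the fixed vector $U_t^{-1}G$ in place of $G$, and using $\norm{X_k}_\op\le\sqrt2\eps$.

\section{Controlling the Bosonization Error}
\label{sec:error}

On $\cP_n$, \eqref{eq:bbound} bounds the norm of $J$ only by $\sqrt{n!}$, which is too weak to estimate $Je^z$ term by term. We write this state as an average of Slater determinants instead.

\begin{lemma}[Number of Pairs]
\label{lem:number}
Let $0\le t\le T$ and $\zeta_t:=Je^{z_t}$. For all $n$ and all $p\in\cP_{\le n}$,
\begin{equation}
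\label{eq:number}
\norm{(\cN+1)^n\zeta_t}\le\Lambda^{C_n}\norm{\zeta_t}\;,\qquad\norm{J(pe^{z_t})}\le\Lambda^{C_n}\norm p_\pi\norm{\zeta_t}\;.
\end{equation}
\end{lemma}
\begin{proof}
Let $\eta:=1-\norm{Z_t}_\op$ and $\rho:=e^{\eta/4}$, and use the decomposition \eqref{eq:takagi} of $Z_t$. Then $\rho^2\le2$ and $\rho^2s_j\le e^{-\eta/2}\le1-\eta/4$. Suppose first that only finitely many $s_j$ are nonzero. With independent real standard Gaussians $g_j$, put $G:=\rho\sum_j\sqrt{s_j}\,g_jE_j$. The $b^*(E_j)$ commute and are nilpotent, so
\[
\rho^{\cN}\zeta_t=e^{\rho^2B(Z_t)}\Omega=\mathbb E\,e^{b^*(G)}\Omega\;.
\]
The vectors $b^*(G)^i\Omega$ are mutually orthogonal, and by \eqref{eq:bbound} their norms are at most $\sqrt{i!}\,\norm G_2^i$. Hence $\norm{e^{b^*(G)}\Omega}\le e^{\norm G_2^2/2}$, and
\[
\norm{\rho^{\cN}\zeta_t}^2\le\big(\mathbb E\,e^{\norm G_2^2/2}\big)^2=\prod_j(1-\rho^2s_j)^{-1}\le\exp\Big(\frac8\eta\sum_js_j\Big)=e^{16\norm{z_t}_\pi/\eta}\;.
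\]
We used $-\log(1-x)\le x/(1-x)$. The bound extends to infinitely many $s_j$ by truncation, since $z\mapsto Je^z$ is continuous on $\cP_2$. With $n_0:=32\norm{z_t}_\pi/\eta^2$ it reads
\[
\langle\zeta_t,e^{\eta(\cN-n_0)/2}\zeta_t\rangle\le1\le\norm{\zeta_t}^2\;.
\]
Now $(\cN+1)^{2n}\le C_n(n_0+1)^{2n}+C_n\eta^{-2n}e^{\eta(\cN-n_0)/2}$, and both $n_0$ and $\eta^{-1}$ are at most $\Lambda^C$ by Proposition~\ref{prop:bos}. This proves the first claim. For a monomial $p$ we have $J(pe^{z_t})=b^*(G_1)\cdots b^*(G_n)\zeta_t$, so the second claim follows from the first and \eqref{eq:bbound}.
\end{proof}

\begin{lemma}[Bound on the Bosonization Error]
\label{lem:E}
For $0\le t\le T$ and every $n$, the operator $\cE_t$ maps $\cP_{\le n}$ to $\cP_{\le n+6}$ and is strongly continuous in $t$. For $p\in\cP_{\le n}$ and $X\in\fK$,
\begin{equation}
\label{eq:E}
\norm{\cE_tp}_\pi\le\eps\Lambda^{C_n}\norm p_\pi\;,\qquad\norm{e^{-z_t}\beta_Xe^{z_t}p}_\pi\le\Lambda^{C_n}\norm X_\op\norm p_\pi\;.
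\end{equation}
\end{lemma}
\begin{proof}
The operator $\delta_A$ is a derivation. So is $[\beta_X,c^*(G)]$, which sends $c^*(G')$ to $c^*(GX^*G'+G'X^*G)$. Thus $\delta_A$ and $\beta_X$ are differential operators of order one and two, and the commutator expansions terminate:
\[
e^{-z}\delta_Ae^z=\delta_A+[\delta_A,z]\;,\qquad e^{-z}\beta_Xe^z=\beta_X+[\beta_X,z]+\frac12[[\beta_X,z],z]\;.
\]
Since $\delta_A$ preserves the degree and $\beta_X$ lowers it by one, these operators raise the degree by at most three. By \eqref{eq:opnorms}, their norms on $\cP_{\le n}$ are at most $C_n(1+\norm z_\pi)^2$ times $\norm A_\op$ and $\norm X_\op$, respectively. This gives the second bound in \eqref{eq:E}. With $\norm{F_k}_\op\le\sqrt2$ and $\norm{X_k}_\op\le\sqrt2\eps$, it also gives $\norm{\tilde\fe_kp}_\pi\le\eps\Lambda^{C_n}\norm p_\pi$.

The operator $\varphi_k$ raises the degree by at most one and has norm at most $\Lambda^{C_n}\jb k$. The first bound now follows from \eqref{eq:ME} and \eqref{eq:V}. Strong continuity holds on monomials by the strong continuity of $F_k(t)$ and dominated convergence, and then on $\cP_{\le n}$ by density.
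\end{proof}

\section{Proof of Theorems \ref{thm:general} and \ref{thm:main}}
\label{sec:proofmain}

\begin{lemma}[Bootstrap Step]
\label{lem:step}
Suppose that the defect $r$ of $p$ is continuous with values in $\cP_{\le n}$ and satisfies $\norm{r(t)}_\pi\le\Lambda^a\eps^j$ on $[0,T]$. Let $p'$ solve $(i\partial_t-\cM_t)p'=-r$ with $p'(0)=0$. Then the defect of $p+p'$ is $-\cE_tp'$. It is continuous with values in $\cP_{\le n+6}$, and
\[
\norm{\cE_tp'(t)}_\pi\le\Lambda^{a+C_n}\eps^{j+1}\;.
\]
\end{lemma}
\begin{proof}
The formula for the defect follows from \eqref{eq:defect}. By Duhamel's formula, Proposition~\ref{prop:bos}, and $T\le\Lambda$, we have $p'(t)\in\cP_{\le n}$ and $\norm{p'(t)}_\pi\le\Lambda^{a+C_n}\eps^j$. Now apply Lemma~\ref{lem:E}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $p$ have a continuous defect $r$ with values in $\cP_{\le n'}$. By \eqref{eq:defect}, unitarity of $\cU$, and Lemma~\ref{lem:number},
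\begin{equation}
\label{eq:stability}
\norm{\cU(t,0)\nu_0J(p(0)e^{z_0})-\nu_tJ(p(t)e^{z_t})}\le\Lambda^{C_{n'}}\int_0^t\norm{r(s)}_\pi\norm{\nu_s\zeta_s}\di s\;.
\end{equation}
We first take $p\equiv1$, whose defect $-\cE_t1$ has degree at most six and norm at most $\eps\Lambda^C$. Since $\norm{\nu_0\zeta_0}=1$, we get
\[
\norm{\nu_t\zeta_t}\le1+\eps\Lambda^C\int_0^t\norm{\nu_s\zeta_s}\di s\;.
\]
With $C_*:=C+1$, the assumption $\eps\Lambda^{C_*}\le1$ implies $\norm{\nu_t\zeta_t}\le e$ on $[0,T]$.

Next, $p_0$ has the defect $-\cE_tp_0\in\cP_{\le n+6}$, of norm at most $\eps\Lambda^{C_n}$. The corrections produced by repeated use of Lemma~\ref{lem:step} are precisely the $p_j$ of \eqref{eq:recursion}. After $m$ steps, $p_0+\dots+p_m$ has a defect in $\cP_{\le n+6m+6}$ of norm at most $\Lambda^{C_{m,n}}\eps^{m+1}$. Inserting this into \eqref{eq:stability} proves the theorem.
\end{proof}

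\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $z_\ini=0$, $p_\ini=1$, and $T=t$, so that $\Lambda\le4\sigma e^t$ and $p_j$ has degree at most $6j$. Let $m\ge0$. If $\eps\Lambda^{C_*}>1$, then $\norm{\psi_t-\psi_t^{(m)}}\le2\le2(\eps\Lambda^{C_*})^{m+1}$. Otherwise, \eqref{eq:picture}, $\norm{\xi_t}=1$, and Theorem~\ref{thm:general} give
\[
\norm{\psi_t-\psi_t^{(m)}}\le2\norm{\xi_t-\xi_t^{(m)}}\le2\Lambda^{C_m}\eps^{m+1}\;.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:occ}}
\label{sec:proofocc}

We now work with the exact solution $\xi_t$ and keep track of the powers of $\sigma$. In this section, $a\lesssim b$ means $a\le Ce^{Ct}b$, where $t$ is the largest time involved. We use Duhamel's formula for a bounded operator $K$ on $\cH$,
\begin{equation}
\label{eq:duhamel}
K\,\cU(t,s)=\cU(t,s)K+i\int_s^t\cU(t,\tau)[L_\tau,K]\,\cU(\tau,s)\di\tau\;,
\end{equation}
together with the exact commutator
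\begin{equation}
\label{eq:Lcomm}
[L_s,\dG(A)]=\int\hat V(l)\Big(\eps\,\dG([F_l(s),A])\,\Phi_l(s)+\frac{\eps^2}2\dG\big([F_l(s),[F_l(s),A]]\big)\Big)\di l\;.
\end{equation}
By \eqref{eq:pauli} and \eqref{eq:comm2}, the commutator of two fields is bounded uniformly in $N$:
\begin{equation}
\label{eq:fieldcomm}
\norm{[\Phi_l(s),\Phi_k(t)]}_\op\le\eps^2N\norm{[F_l(s),F_k(t)]}_\op\le C\jb k\jb le^{C_0(t-s)}\;.
\end{equation}
This closes the equation for the density fluctuations. The same mechanism was used by Golse and Paul \cite{GP19} for product states and weak norms. We combine the fields and the number of pairs in the norms
\[
|\phi|_s:=\norm\phi+\frac{\norm{(\cN+1)^{\frac12}\phi}}{\sigma^2e^{2C_0s}}+\sup_{t\ge s}\sup_k\frac{\norm{\Phi_k(t)\phi}}{\sigma\jb ke^{C_0t}}\;.
\]

\begin{lemma}[A-Priori Bounds]
\label{lem:apriori}
We have $|\xi_t|_t\lesssim1$ and $|\Phi_k(t)\xi_t|_t\lesssim\sigma\jb k$.
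\end{lemma}
\begin{proof}
Let $\phi_\tau:=\cU(\tau,s)\phi$ and $s\le\tau\le t$. By \eqref{eq:Lcomm} and \eqref{eq:fieldcomm},
\[
\norm{[L_\tau,\Phi_k(t)]\phi_\tau}\le C\jb ke^{C_0(t-\tau)}\!\int|\hat V(l)|\jb l\big(\norm{\Phi_l(\tau)\phi_\tau}+\norm{\phi_\tau}\big)\di l\le C\sigma\jb ke^{C_0t}|\phi_\tau|_\tau\;.
\]
Moreover $[\Phi_l,\cN]=b(X_l)-b^*(X_l)$, so \eqref{eq:bbound} and \eqref{eq:Xbounds} give
\[
\partial_\tau\norm{(\cN+1)^{\frac12}\phi_\tau}\le\int|\hat V(l)|\norm{X_l(\tau)}_2\norm{\Phi_l(\tau)\phi_\tau}\di l\le C\sigma^2e^{2C_0\tau}|\phi_\tau|_\tau\;.
\]
With \eqref{eq:duhamel}, these estimates yield $|\phi_{s'}|_{s'}\le|\phi|_s+C\int_s^{s'}|\phi_\tau|_\tau\di\tau$. Hence
\begin{equation}
\label{eq:propnorm}
|\cU(t,s)\phi|_t\le e^{C(t-s)}|\phi|_s\;.
\end{equation}
By Lemma~\ref{lem:basic} and \eqref{eq:Xbounds}, $|\Omega|_s\le C$ and $|b^*(X)\Omega|_0\le C\norm X_2$. The first claim follows.

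Next, $|\dG(A)\phi|_s\le CN\norm A_\op|\phi|_s$ for bounded $A$. Indeed, $[\Phi_k,\dG(A)]=\eps\,\dG([F_k,A])$, and $\dG(A)$ is a sum of three operators of norm at most $N\norm A_\op$ that change $\cN$ by $-1$, $0$, and $1$. We apply \eqref{eq:duhamel} with $K=\Phi_k(t)$ to $\Omega$, use $\Phi_k(t)\Omega=b^*(X_k(t))\Omega$, and estimate the result with \eqref{eq:Lcomm}, \eqref{eq:fieldcomm}, and \eqref{eq:propnorm}. For the locally bounded function $g(t):=\sup_k\jb k^{-1}|\Phi_k(t)\xi_t|_t$ we obtain
\[
g(t)\le C\sigma e^{Ct}+C\int_0^te^{C(t-s)}\big(g(s)+|\xi_s|_s\big)\di s\;.
\]
Gr\"onwall's lemma gives the second claim.
\end{proof}

To treat both bounds of \eqref{eq:occ} together, we measure observables by
\[
\norm A_\star:=\min\{\norm A_1,\ \sigma^2\eps^{-2}\norm A_\op\}\;.
\]
The projection onto a single mode has $\norm A_\star=1$. Also, $\norm{[F_l(s),A]}_\star\le2\sqrt2\norm A_\star$. The bootstrap starts from
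\begin{equation}
\label{eq:seed}
\norm{\dG([F_l(s),A])\phi}\lesssim\jb l\norm A_\star|\phi|_s\;.
\end{equation}
With $\norm A_1$ on the right, this is the Pauli bound \eqref{eq:pauli}. For the other alternative, split $\dG(\cdot)=\tr P(\cdot)+\Xi(\cdot)$. The trace is at most $\norm{[F_l(s),P]}_1\norm A_\op$ and is controlled by \eqref{eq:comm1}. The second part is controlled by \eqref{eq:Xibound}, because $\sqrt N\le\eps^{-2}$ for $d\ge2$. Two passes through Duhamel's formula now gain a factor $\sigma\eps$ each.

\begin{lemma}[Bootstrap for Occupation Numbers]
\label{lem:occ}
For every bounded self-adjoint $A$,
\begin{align}
\norm{\cU(t,0)^*\dG(A)\xi_t-\dG(A)\Omega}&\lesssim\sigma\eps\norm A_\star\;,\label{eq:pass1}\\
|\langle\xi_t,\Xi(A)\xi_t\rangle|&\lesssim\sigma^2\eps^2\norm A_\star\;.\label{eq:pass2}
\end{align}
\end{lemma}
\begin{proof}
\underline{First pass:} By \eqref{eq:duhamel}, the left side of \eqref{eq:pass1} is at most $\int_0^t\norm{[L_s,\dG(A)]\xi_s}\di s$. By \eqref{eq:Lcomm}, \eqref{eq:seed}, and Lemma~\ref{lem:apriori},
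\[
\norm{[L_s,\dG(A)]\xi_s}\lesssim\norm A_\star\int|\hat V(l)|\jb l\big(\eps|\Phi_l(s)\xi_s|_s+\eps^2|\xi_s|_s\big)\di l\lesssim\sigma\eps\norm A_\star\;.
\]

\noindent\underline{Bosonizing the field equation:} Let $y_k(t):=\cU(t,0)^*\Phi_k(t)\xi_t$ and $I:=i[F_l(s),F_k(t)]$. The commutator $i[\Phi_l(s),\Phi_k(t)]=\eps^2\dG(I)$ is the sum of its bosonic value $\kappa_{kl}(t,s)$ and the deviation $\eps^2\Xi(I)$. Thus \eqref{eq:duhamel} and \eqref{eq:Lcomm} give
\begin{equation}
\label{eq:y}
y_k(t)=b^*(X_k(t))\Omega+e_k(t)+\int_0^t\!\!\int\hat V(l)\kappa_{kl}(t,s)y_l(s)\di l\di s\;,
\end{equation}
where
\[
e_k(t):=\int_0^t\!\!\int\hat V(l)\,\cU(s,0)^*\Big(\eps^2\Xi(I)\Phi_l(s)+\frac{\eps^3}2\dG([F_l(s),I])\Big)\xi_s\di l\di s\;.
\]
Lemma~\ref{lem:apriori} gives $\norm{(\cN+1)^{1/2}\Phi_l(s)\xi_s}\lesssim\sigma^3\jb l$. With \eqref{eq:pauli}, \eqref{eq:Xibound}, and \eqref{eq:comm2}, we obtain
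\begin{equation}
\label{eq:ek}
\norm{e_k(t)}\lesssim\jb k\big(\eps^2\sqrt N\hbar\,\sigma^3+\eps^3N\hbar\big)=\jb k\,\eps\big(\hbar^{\frac12}\sigma^3+1\big)\le C\jb k\,\eps\sigma^2\;,
\end{equation}
using $\sigma^2\le3/\hbar$ in the last step.

\smallskip
\noindent\underline{Second pass:} With $A_k:=i[F_k(t),A]$ we have
\begin{equation}
\label{eq:derivative}
\partial_t\langle\xi_t,\Xi(A)\xi_t\rangle=\eps\int\hat V(k)\Re\langle y_k(t),\cU(t,0)^*\dG(A_k)\xi_t\rangle\di k\;.
\end{equation}
Fix $k$ and $t$, and let $\chi:=\dG(A_k)\Omega$. Since $\norm{y_k(t)}\lesssim\sigma\jb k$, \eqref{eq:pass1} applied to $A_k$ shows that
\[
|\langle y_k(t),\cU(t,0)^*\dG(A_k)\xi_t-\chi\rangle|\lesssim\sigma^2\eps\jb k\norm A_\star\;.
\]
By \eqref{eq:seed}, $\norm\chi\lesssim\jb k\norm A_\star$. For $s\le t$, \eqref{eq:Xbounds} gives
\[
|\langle\chi,b^*(X_l(s))\Omega\rangle|=|\tr A_kX_l(s)|\lesssim\eps\jb l\norm A_\star\;.
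\]
We take the inner product of \eqref{eq:y} with the fixed vector $\chi$ and apply Lemma~\ref{lem:volterra} to $g_l(s):=\langle\chi,y_l(s)\rangle$. Together with \eqref{eq:ek}, this yields $|\langle\chi,y_k(t)\rangle|\lesssim\sigma^2\eps\jb k^2\norm A_\star$. By \eqref{eq:V}, the modulus of \eqref{eq:derivative} is therefore $\lesssim\sigma^2\eps^2\norm A_\star$. Integration from $\langle\Omega,\Xi(A)\Omega\rangle=0$ proves \eqref{eq:pass2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:occ}]
By \eqref{eq:picture}, $\langle\xi_t,\Xi(A)\xi_t\rangle=\tr Au_t^*(\gamma_t-\omega_t)u_t$. In \eqref{eq:pass2}, the supremum over self-adjoint $A$ with $\norm A_1\le1$ gives the first bound of \eqref{eq:occ}. The supremum over those with $\norm A_\op\le1$ gives the second.
\end{proof}

\section{Proof of Theorem \ref{thm:clt} and Proposition \ref{prop:opt}}
\label{sec:proofclt}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
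Take $z_\ini=0$, $p_\ini=1$, and $T=t$, and drop the index $t$. Let $F:=u^*Ou$, $X:=\eps QFP$, and $\Phi:=\eps\Xi(F)$, so that $\norm X_2\le R$ and $\norm X_\op\le\eps$. With $\hat\zeta:=\zeta/\norm\zeta$, it suffices by \eqref{eq:main} to estimate
\[
g(\lambda):=\langle\hat\zeta,e^{i\lambda\Phi}\hat\zeta\rangle\;.
\]
Let $G:=(1-Z)^{-1}X$, where the real-linear inverse is given by the Neumann series. Then $\norm G_2\le\Lambda^CR$. Since $G=X+ZG$, \eqref{eq:extra} gives $\norm G_\op\le\eps\Lambda^CR$. Put
\[
K:=G^*-ZG\;,\qquad\mathsf a:=\dG(K)=b(G)-b^*(ZG)\;.
\]
Then $\Phi=\mathsf a+\mathsf a^*+\eps D(F)$. Lemma~\ref{lem:dyson} gives $\mathsf a\zeta=-J(\beta_Ge^z)$, so \eqref{eq:pauli}, \eqref{eq:number}, and \eqref{eq:E} imply
\begin{equation}
\label{eq:annih}
\norm{\mathsf a\hat\zeta}+\eps\norm{D(F)\hat\zeta}\le\eps\Lambda^CR\;.
\end{equation}
Let $K_\lambda:=e^{-i\lambda\eps F}Ke^{i\lambda\eps F}$. Then $\norm{K_\lambda-K}_2\le2\eps|\lambda|\norm K_2$ and, since $\tr PK=0$,
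\begin{equation}
\label{eq:shift}
\mathsf a\,e^{i\lambda\Phi}=e^{i\lambda\Phi}\big(\mathsf a+\Xi(K_\lambda-K)+\tr PK_\lambda\big)\;.
\end{equation}
From $\eps[F,P]=X-X^*$ we get $\partial_\lambda\tr PK_\lambda=i\tr(X-X^*)K_\lambda$. At $\lambda=0$, using $X=G-ZG$,
\[
\tr(X-X^*)K=\langle G,X\rangle+\langle X,ZG\rangle=\norm G_2^2-\norm{ZG}_2^2=\norm{U^{-1}G}_2^2\;.
\]
This equals $v:=v_t(O)$, because \eqref{eq:extra} gives $\Theta^{\mathsf T}X=U^*(1+Z)(1-Z)G=U^{-1}G$. Hence $|\tr PK_\lambda-i\lambda v|\le\eps\Lambda^CR^2\lambda^2$. Now
\[
g'(\lambda)=i\langle\hat\zeta,\mathsf a\,e^{i\lambda\Phi}\hat\zeta\rangle+i\langle(\mathsf a+\eps D(F))\hat\zeta,e^{i\lambda\Phi}\hat\zeta\rangle\;.
\]
We insert \eqref{eq:shift} and use \eqref{eq:annih}, \eqref{eq:Xibound}, and \eqref{eq:number} to find
\[
|g'(\lambda)+\lambda v\,g(\lambda)|\le\eps\Lambda^CR^2(1+|\lambda|)^2\;.
\]
As $g(0)=1$ and $v\ge0$, variation of constants completes the proof.
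\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:opt}]
In this proof the constants may depend on $V$ and $\ell$, and all times are at most one. Translations commute with $\omega$. For $|k|=1$, $\norm{[e^{ik\cdot x},\omega]}_1$ is the cardinality of the symmetric difference of $B_{\mathrm F}$ and $B_{\mathrm F}+k$, which is at most $2(2k_{\mathrm F}+1)^{d-1}\le CN\hbar$. So $\sigma\le C$.

\smallskip
\noindent\underline{Creation of two pairs:} Let $X:=X_\ell(0)$ and $\chi:=b^*(X)^2\Omega$. By Lemma~\ref{lem:basic} and \eqref{eq:Xbounds}, the norms of $\chi$, $L_s\chi$, and $L_s\Omega$ are bounded. Hence $\norm{\xi_s-\Omega}\le Cs$ and
\[
\langle\chi,\xi_t\rangle=-i\int_0^t\langle\chi,L_s\Omega\rangle\di s+\cO(t^2)\;.
\]
The component of $L_s\Omega$ with $\cN=2$ is $\frac12\sum_k\hat V(k)b^*(X_k(s))^2\Omega$. By Lemma~\ref{lem:dyson},
\[
\langle\chi,L_s\Omega\rangle=\sum_k\hat V(k)\big(\langle X,X_k(s)\rangle^2-\langle X,X_k(s)X^*X_k(s)\rangle\big)\;.
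\]
The second inner product is $\cO(\eps^2)$. Since $W_s$ is constant, $u_s$ is the free evolution up to a phase. With $\mathcal L:=\{q\in B_{\mathrm F}:q+\ell\notin B_{\mathrm F}\}$, \eqref{eq:fk} and the symmetry $q\mapsto-q$ give
\[
\langle X,X_k(s)\rangle=\delta_{k,\ell}\,\eps^2\sum_{q\in\mathcal L}e^{is\hbar(|q+\ell|^2-|q|^2)}\;.
\]
The phases are $\cO(s)$. Each coset of $\ZZ\ell$ that meets $B_{\mathrm F}$ contains a point of $\mathcal L$ and at most $2k_{\mathrm F}+1$ points of $B_{\mathrm F}$, so $\eps^2|\mathcal L|\ge c$. For $t\le t_0$ with $t_0$ small, and for large $k_{\mathrm F}$, we conclude that
\begin{equation}
\label{eq:twopairs}
|\langle\chi,\xi_t\rangle|\ge ct\;,\qquad\text{and hence}\qquad\norm{b(X)\xi_t}\ge ct\;.
\end{equation}

\noindent\underline{The density matrix:} We have $\langle\xi_t,\cN\xi_t\rangle\le\norm{\gamma_t-\omega_t}_1$, and $\norm{a(g)\xi_t}^2\le\norm{\gamma_t-\omega_t}_\op$ for unit vectors $g$ in the range of $Q$. So \eqref{eq:svd} gives
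\[
\norm{b(X)\xi_t}^2\le\min\big\{\norm X_2^2\norm{\gamma_t-\omega_t}_1,\ \norm X_1^2\norm{\gamma_t-\omega_t}_\op\big\}\;.
\]
Both lower bounds follow from \eqref{eq:twopairs}, $\norm X_2\le C$, and $\norm X_1\le C\eps^{-1}$.

\smallskip
\noindent\underline{Distance from Slater determinants:} By \eqref{eq:picture} it suffices to bound $r:=\norm{\xi_t-\phi}$ from below for Slater determinants $\phi$, and we may assume $r\le\frac14$. Let $\Pi_n$ be the projection onto $\cN=n$. For small $t_0$ we have $\norm{\Pi_0\xi_t}\ge\frac34$, and \eqref{eq:twopairs} gives $\norm{\Pi_2\xi_t}\ge ct$. Since $\Pi_1\zeta_t=0$, \eqref{eq:main} gives $\norm{\Pi_1\xi_t}\le C\eps$.

The overlap $\alpha:=\langle\Omega,\phi\rangle$ satisfies $|\alpha|\ge\frac12$. Therefore the span of the orbitals of $\phi$ is the graph of some $G\in\fK$ over the range of $P$, and $\phi=\alpha(1+G)^{\otimes N}\Omega=\alpha e^{b^*(G)}\Omega$ (this is Thouless' parametrization \cite{Tho60}). Thus $\norm{\Pi_1\phi}=|\alpha|\norm G_2$ and $\norm{\Pi_2\phi}\le|\alpha|\norm G_2^2\le2\norm{\Pi_1\phi}^2$. It follows that
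\[
ct-r\le2(r+C\eps)^2\le r+C\eps^2\;,
\]
so $r\ge ct/3$ for large $k_{\mathrm F}$.
\end{proof}

\end{document}
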